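# SIMPLY CONNECTED SYMPLECTIC FANO MANIFOLDS WHICH ARE NOT UNIRULED

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $(X,\omega)$ be a closed symplectic manifold with $c_1(X)=[\omega]$. If $\omega$ is Kähler, then $X$ is simply connected and is covered by rational curves. We construct simply connected examples, of real dimension 52, in which the holomorphic spheres of a tame almost complex structure all miss an open set. Their volumes and Euler characteristics are unbounded.

*2020 Mathematics Subject Classification.* Primary: 53D45, 53D05. Secondary: 14J45, 22E40, 53C28.

## 1. Introduction

Let $(X,\omega)$ be a closed connected symplectic manifold. It is called *Fano*, or monotone, if
$$c_1(X)=[\omega]\in H^2(X;\mathbb R).$$
It is called *uniruled* if, in some non-zero homology class, there is a non-zero genus zero Gromov–Witten invariant with a point insertion (see [HLR]). In that case, for every almost complex structure $J$ tamed by $\omega$, every point of $X$ lies on a non-constant $J$-holomorphic sphere.

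A complex Fano manifold is covered by rational curves [Mo], and is therefore uniruled in this sense ([Ko], [Ru]). It is also simply connected, and there are finitely many deformation types in each dimension ([Ca], [KMM]). A basic question in symplectic birational geometry (see [LR]) is whether Mori's theorem holds for symplectic Fano manifolds. We show that it fails even when $X$ is required to be simply connected.

**Theorem 1.** *For every $g\ge0$ there is a simply connected symplectic Fano manifold $X$ of real dimension $52$, with a tame almost complex structure $J$ and a non-empty open set $U$, such that no non-constant closed connected $J$-holomorphic curve of genus at most $g$ meets $U$. In particular, $X$ is not uniruled.*

**Theorem 2.** *For each $g$, the manifold $X$ may be chosen with $c_1^{26}[X]$ and $\chi(X)$ arbitrarily large.*

Symplectic Fano manifolds are known to be uniruled in dimension 4 ([Liu], [OO]) and in the presence of a Hamiltonian circle action [Mc2]. Fine & Panov [FP] found non-Kähler ones among Reznikov's twistor spaces of hyperbolic manifolds [Re], and Evans [Ev] studied their quantum cohomology in dimension 12. Other adjoint orbits whose Chern form is proportional to the symplectic form are studied in [DG]. The compact quotients of these non-compact orbits all have infinite fundamental group.

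We take an adjoint orbit of $Sp(4,2)$, divide it by a lattice generated by elements of order three, and resolve the singularities. Killing the fundamental group by resolving an orbifold is the method of [FP] for the case $c_1=0$. Here the resolution must have a prescribed size, so we need a global model for the orbit.

In a simply connected manifold, spheres can no longer be controlled by lifting them to a non-positively curved universal cover. We control them instead by a Poincaré inequality, which comes from the fact that surfaces of bounded genus have uniformly bounded Assouad–Nagata dimension. The remaining curves are moved off an open set by a perturbation of the kind used by Lee & Parker [LP].

In §2 we describe the orbit, and in §3 the resolution. The lattice is constructed in §4 and the manifold $X$ in §5. In §6 we show that curves of bounded genus cannot travel far in $X$. The two theorems are proved in §7 and §8.

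## 2. The twistor space.

Regard $\mathbb H^6$ as a space of columns, with scalars acting on the right. Let $h=\mathrm{diag}(1,1,1,1,-1,-1)$, and let $G=Sp(4,2)$ be its isometry group. The positive subspaces $W\subset\mathbb H^6$ of dimension 4 form the symmetric space $D$ of $G$, which has rank 2 and dimension 32. We identify $T_WD$ with $\mathrm{Hom}_{\mathbb H}(W^\perp,W)$. At the base point, $v\in\mathbb H^{4\times2}$ corresponds to
$$X_v=\begin{pmatrix}0&v\\ v^*&0\end{pmatrix}\in\mathfrak g,$$
and the metric is $(v,w)=\mathrm{Re\,tr}(v^*w)$.

Let $Z$ be the space of pairs $(W,I)$, where $I$ is an $\mathbb H$-linear isometry of $W$ with $I^2=-1$. The projection $p:Z\to D$ has fibre $F=Sp(4)/U(4)$, so $Z$ is simply connected of dimension 52. Equivalently,
$$Z=\{f\in\mathbb H^{6\times4}: f^*hf=1\}/U(4),$$
where $W$ is spanned by the columns of $f$ and $If=fi$.

On $\mathbb H^{6\times4}$ put
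$$\langle\xi,\eta\rangle=\mathrm{Re\,tr}(\xi^*h\eta),\qquad \lambda_f(\eta)=\tfrac1{2\pi}\langle fi,\eta\rangle,\qquad \omega=d\lambda .$$
In complex coordinates, $\omega=\frac{i}{2\pi}\sum\pm\,dz\wedge d\bar z$. The moment map of $U(4)$ is the complex part of $f^*hf$, so $\omega$ descends to a closed $G$-invariant form on $Z$.

A tangent vector to $Z$ is a pair $\xi=(a,v)$. Here $v=dp(\xi)$, and $a=\nabla_\xi I$ is a skew endomorphism of $W$ which anticommutes with $I$. Following [ES], we define
$$J_0(a,v)=(-Ia,\,Iv).$$
At the base point, $\xi$ is represented by the matrix with blocks $A$ and $v^*$, where $a=2Ai$. The map $J_0$ multiplies these blocks on the right by $i$ and $-i$ respectively. Thus
$$\pi\,\omega(\xi,J_0\xi)=|A|^2+|v|^2,$$
so $\omega$ is symplectic and tames $J_0$.

**Proposition 2.1.** *Suppose that a discrete subgroup of $G$ acts freely on an open subset of $Z$. Then $c_1=[\omega]$ on the quotient.*

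*Proof.* Let $S$ be the bundle spanned over $\mathbb C$ by the columns of $f$. The form $\lambda$ defines an invariant connection on $\det S^*$ with Chern form $\omega$.

With respect to $J_0$, the vertical tangent bundle is $\mathrm{Sym}^2S^*$, and the horizontal one is the conjugate of $\mathrm{Hom}_{\mathbb C}(S,W^\perp)$. The bundle $W^\perp$ has structure group $Sp(2)\subset SU(4)$. So the two determinants are $(\det S^*)^5$ and $(\det S^*)^{-4}$, and hence $\det TZ\cong\det S^*$ equivariantly. ∎

For a smooth function $\varphi$ on an open subset of $D$, with gradient $\nu$, define a 1-form on the corresponding part of $Z$ by
$$\theta_\varphi(a,v)=(I\nu,v).$$
Since the Levi-Civita connection has no torsion,
$$d\theta_\varphi\big((a,v),(b,w)\big)=(a\nu,w)-(b\nu,v)+(I\nabla_v\nu,w)-(I\nabla_w\nu,v).\tag{2.1}$$
The first two terms cancel when $(b,w)=J_0(a,v)$, and so
$$d\theta_\varphi(\xi,J_0\xi)=\mathrm{Hess}\,\varphi(v,v)+\mathrm{Hess}\,\varphi(Iv,Iv).\tag{2.2}$$

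Let $u$ be a $J_0$-holomorphic map from a Riemann surface with local coordinate $s+it$, and put $\bar u=p\circ u$. Then $\bar u_t=I\bar u_s$. So $\bar u$ is weakly conformal, with area form $dA=|\bar u_s|^2\,ds\wedge dt$. Furthermore
$$u^*\theta_\varphi=*\,d(\varphi\circ\bar u).$$
Hence (2.2) shows that $\varphi\circ\bar u$ is subharmonic whenever $\varphi$ is convex.

**Proposition 2.2.** *There is a smooth function $\beta$ on $D$ and a constant $c>0$ such that $|\nabla\beta|=1$ and*
$$d\theta_\beta(\xi,J_0\xi)\ge c\,|v|^2\qquad\text{for all }\xi=(a,v).$$

*Proof.* Let $\beta$ be the Busemann function of a regular geodesic ray. Its Hessian is the non-negative operator $|\mathrm{ad}\,X_\nu|$, whose kernel is the tangent space of a maximal flat (see [Eb]).

The upper left block of $[X_v,X_{Iv}]$ is $-(vv^*I+Ivv^*)$, and its product with $I$ has real trace $2|v|^2$. So, for $v\ne0$, the vectors $v$ and $Iv$ are never tangent to a common flat. Thus (2.2) is positive for $v\neq 0$, and compactness gives $c$ over one point of $D$. The same $c$ works everywhere, because the stabiliser of $d\beta$ in $G$ is transitive on $D$. ∎

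## 3. Resolving a fixed locus.

Let $\sigma_0=\mathrm{diag}(1,1,1,1,1,e^{2\pi i/3})$. Its centraliser is $G_0=Sp(4,1)\times U(1)$. Its fixed set in $D$ is the symmetric space $D_0$ of $Sp(4,1)$, and its fixed set in $Z$ is $p^{-1}(D_0)$. In this section we resolve $Z/\langle\sigma_0\rangle$.

Write a quaternionic matrix as $B=B_{\mathbb C}+B_j$, where the first term commutes with $i$ and the second anticommutes with it. Put $h'=\mathrm{diag}(1,1,1,1,-1)$ and
$$P=\{x\in\mathbb H^{5\times4}: x^*h'x\text{ is complex and positive definite}\}.$$
Give $\mathbb C^8=\{z=(z_1,z_2):z_r\in\mathbb C^4\}$ the form $\frac i{2\pi}\sum dz\wedge d\bar z$, and put $m(z)=z_1z_1^*+z_2z_2^*$. Let $\gamma\in U(4)$ act by $(x,z)\mapsto(x\gamma,\gamma^{-1}z)$, and define
$$N=\{(x,z)\in P\times\mathbb C^8: x^*h'x=1+m(z)\}/U(4).\tag{3.1}$$
The group $Sp(4,1)$ acts on $x$, and $U(1)$ acts on $(z_1,z_2)$ with weights $(-1,1)$.

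The next result is a global Moser argument, in the spirit of [Mc1].

**Proposition 3.1.** *The manifold $P$ is symplectic, and the reduction $N$ is $G_0$-equivariantly symplectomorphic to $Z$.*

*Proof.* Let $x$ denote the first five rows of $f$, and $y$ the last. For $0\le t\le1$, consider the $U(4)$-invariant submanifold
$$Y_t=\{(x,y): x^*h'x=B_t\},\qquad B_t=1+(y^*y)_{\mathbb C}+t\,(y^*y)_j .$$
The matrix $B_t-1$ is a convex combination of $y^*y$ and $-i\,y^*y\,i$, so $B_t\geq1$.

We have $Y_1/U(4)=Z$. If we write $y=z_1^*+jz_2^*$, then we also have $Y_0/U(4)=N$. The substitution $x=x_0B_t^{1/2}$ identifies every $Y_t$, equivariantly, with
$$Y=\{x_0:x_0^*h'x_0=1\}\times\mathbb H^4 .$$

We first show that the kernel of $\omega$ on $Y_t$ is tangent to the $U(4)$-orbits. The equations of $Y_t$ are
$$\mathrm{Re\,tr}\,\Theta(x^*h'x-B_t)=0,$$
where $\Theta$ runs over the quaternionic Hermitian matrices. Let $2n_\Theta$ be the gradient of the left hand side with respect to $\langle\ ,\ \rangle$. The kernel consists of those vectors $n_\Theta i$ which are tangent to $Y_t$.

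For complex $\Theta$, these vectors generate the action of $U(4)$. For $\Theta=\Theta_j\ne0$, we have $n_\Theta=(x\Theta,ty\Theta)$ and $n_\Theta i=n_{\Theta i}$. Since $\Theta^2$ is complex,
$$\langle n_{\Theta i},n_{\Theta i}\rangle=\mathrm{tr}\,\Theta^2\big(1+(1-t^2)(y^*y)_{\mathbb C}\big)>0 .$$
So $n_\Theta i$ is not tangent to $Y_t$, which proves the claim. The same computation, with $y$ omitted, shows that $P$ is symplectic.

We thus obtain invariant 1-forms $\lambda_t$ on $Y$ whose differentials descend to symplectic forms $\omega_t$ on $Y/U(4)$. The values of $\lambda_t$ on the generators of $U(4)$ do not depend on $t$, so $\dot\lambda_t$ also descends. Define an invariant vector field $\xi_t$ by
$$\iota_{\xi_t}\omega_t=-\dot\lambda_t .$$
It remains to show that its flow exists for $0\le t\le1$.

If $\eta$ is a generator of $Sp(4,1)$, then the derivative of $\lambda_t(\eta)$ along a trajectory is
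$$-\omega_t(\xi_t,\eta)-\omega_t(\eta,\xi_t)=0 .$$
Hence the moment map $xix^*h'$ is constant along trajectories. On the other hand,
$$-\mathrm{Re\,tr}\,(xix^*h')^2=|(B_t)_{\mathbb C}|^2-|(B_t)_j|^2\ \ge\ 4+2|y|^2+|yiy^*|^2,$$
where the right hand side is the value at $t=1$. So $|y|$ is bounded on each trajectory. As $Sp(4,1)$ acts cocompactly on the sets $|y|\le\mathrm{const}$, the flow exists. ∎

We identify $Z$ with $N$ from now on. Let $T^2$ act on $(z_1,z_2,q_1,q_2)\in\mathbb C^8\times\mathbb C^2$ with weights
$$(1,0),\quad(0,1),\quad(1,-2),\quad(-2,1).$$
Let $Q$ be the reduction at the level $(3,3)$, which is the sum of all ten weights. The equations of this level are equivalent to
$$|z_1|^2+2|z_2|^2=9+3|q_1|^2,\qquad 2|z_1|^2+|z_2|^2=9+3|q_2|^2.\tag{3.2}$$
If $z_1=0$, then $z_2$ and $q_1$ are non-zero, and similarly with the indices exchanged. So the action on (3.2) is free, and $Q$ is a manifold.

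The actions of $U(4)$ and $U(1)$, and the map $m$, all descend to $Q$. We may therefore replace $\mathbb C^8$ by $Q$ in (3.1). This gives a symplectic $G_0$-manifold $\widetilde N$, which is a bundle over $p^{-1}(D_0)$ with fibre $Q$.

The equations $q_r=0$ define transverse connected symplectic submanifolds $E_1,E_2\subset\widetilde N$ of codimension 2. Put
$$C_0=\{|z_1|^2+2|z_2|^2\le9\}\cup\{2|z_1|^2+|z_2|^2\le9\}\subset Z .$$
Both $C_0$ and $E_1\cup E_2$ lie in the region $|z|^2\le9$.

**Proposition 3.2.**

1. *$\widetilde N\setminus(E_1\cup E_2)$ is equivariantly symplectomorphic to $(Z\setminus C_0)/\langle\sigma_0\rangle$.*
2. *There are spheres $L_r\subset E_r$ with $E_s\cdot L_r=-3\delta_{rs}$ and $c_1\cdot L_r=[\omega]\cdot L_r=9$.*
3. *The deck transformation $\sigma_0$ is represented by a loop which bounds a disc in the region $|z|^2<10$ of $\widetilde N$.*

*Proof.* Where $q_1q_2\ne0$, we use $T^2$ to make $q_1$ and $q_2$ positive. The remaining group has order three and acts as $\langle\sigma_0\rangle$. This gives (1).

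A fibre of $\widetilde N$ is parametrised by $x=x_0(1+m)^{1/2}$, with $x_0$ fixed. This map from $Q$ to $P$ factors through the convex set of positive complex Hermitian matrices, on which the form of $P$ vanishes. Hence $\omega$ and $c_1(\widetilde N)$ restrict to the symplectic form and the first Chern class of $Q$. Both classes correspond to the character $(3,3)$.

Let $L_1$ be a line in $\{z_2=0,\ q_1=0\}\cong\mathbb P^3$. As $q_2$ does not vanish there, the characters $(1,0)$ and $(0,1)$ have degrees 1 and 2 on $L_1$. Define $L_2$ symmetrically. Then (2) follows.

For (3), take the subset of a fibre on which $z_2=0$, the vector $z_1$ lies on a fixed complex line, and $|z_1|^2\le19/2$. This is a disc, centred at $q_1=0$, whose boundary is the required loop. ∎

## 4. The lattice.

For $\tau\in G$, we write $D_\tau$ for the fixed set of $\tau$ in $D$.

**Proposition 4.1.** *For every $R>0$ there is a cocompact lattice $\Gamma\subset G$, and a conjugation-invariant subset $\mathcal T\subset\Gamma$ consisting of $G$-conjugates of $\sigma_0$, with the following properties.*

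1. *$\mathcal T$ generates $\Gamma$.*
2. *If $\tau,\tau'\in\mathcal T$ are distinct, then $d(D_\tau,D_{\tau'})\ge6R$.*
3. *If $1\ne\gamma\in\Gamma$ and $d(x,\gamma x)\le4R$, then $\gamma$ or $\gamma^{-1}$ lies in $\mathcal T$, and $d(x,D_\gamma)\le d(x,\gamma x)$.*

*Proof.* Let $K=\mathbb Q(\sqrt2)$, and let $\mathbb H_K$ be the Hamilton quaternions over $K$. Let $\mathcal O\subset\mathbb H_K$ be the order generated over $\mathbb Z[\sqrt2]$ by the Hurwitz quaternions. It contains $\zeta=\frac12(-1+i+j+k)$, which has order three. Put
$$h_0=\mathrm{diag}(1,1,1,1,-\sqrt2,-\sqrt2),\qquad \Lambda=\{\gamma\in GL_6(\mathcal O):\gamma^*h_0\gamma=h_0\}.$$
The form $h_0$ has signature $(4,2)$ at the given real place $v_0$ of $K$, and is positive definite at the other. So $\Lambda$ is a cocompact lattice in $G$ by [BH]. It contains $\sigma=\mathrm{diag}(1,1,1,1,1,\zeta)$.

Let $n$ be a large power of 6, and let $\Lambda(n)$ be the principal congruence subgroup of level $n$. Only finitely many conjugacy classes in $\Lambda$ move some point of $D$ by at most $12R$. So we may assume that
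$$d(x,\gamma x)>12R\qquad\text{for all }x\in D\text{ and }1\ne\gamma\in\Lambda(n).\tag{4.1}$$

Let $\mathcal T$ be the set of elements of order three in $\sigma\Lambda(n)$, and let $\Gamma$ be the group which they generate. This is a non-central normal subgroup of the lattice $\langle\sigma\rangle\Lambda(n)$. Since $G$ is simple of real rank 2, Margulis' normal subgroup theorem [Ma] says that such a subgroup has finite index. Thus $\Gamma$ is a cocompact lattice satisfying (1).

Applying (4.1) to $\tau^{-1}\tau'$ gives (2). In the situation of (3), applying (4.1) to $\gamma$ and $\gamma^3$ shows that $\gamma\notin\Lambda(n)$ and $\gamma^3=1$. Moreover $\gamma$ fixes the circumcentre of $\{x,\gamma x,\gamma^2x\}$, which lies within $d(x,\gamma x)$ of $x$. This gives (3).

It remains to show that every $\tau\in\mathcal T$ is conjugate to $\sigma_0$ in $G$. If $\tau-1$ has rank $r$, then $2\,\mathrm{Re\,tr}\,\tau=12-3r$. This is congruent modulo $n$ to $2\,\mathrm{Re\,tr}\,\sigma=9$, so $r=1$.

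The map $T(x)=\tau x\zeta^{-1}$ has order three. It preserves $\mathcal O^6$ and the $K$-valued quadratic form $x^*h_0x$. With $e_6$ the last basis vector, put
$$e=(1+T+T^2)e_6,\qquad d=e^*h_0e .$$
Then $\tau e=e\zeta$, and modulo $n$ we have $e\equiv3e_6$ and $d\equiv-9\sqrt2$. Thus $\tau$ is the identity on $e^\perp$, and it suffices to prove that $d<0$ at $v_0$.

The fixed space of $T$ is $eK(\zeta)$, and the quadratic form on it is $\langle d,3d\rangle$. Its Hasse invariant at a place $v$ is the Hilbert symbol $(d,-3)_v$. We claim that
$$(d,-3)_v=(-\sqrt2,-3)_v\qquad\text{for all }v\ne v_0.\tag{4.2}$$

- If $v$ divides 6, then $d/(-9\sqrt2)$ is a square in $K_v$, provided that $n$ is large.
- At any other finite place, the lattice $\mathcal O^6$ is unimodular, and $\frac13(1+T+T^2)$ is an integral orthogonal projection onto the fixed lattice of $T$. So this fixed lattice is unimodular, and both sides of (4.2) are 1.
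- At the second real place, $d$ and $-\sqrt2$ are both positive.

By Hilbert reciprocity, (4.2) holds at $v_0$ too, and hence $d<0$ there. ∎

## 5. The manifold.

Fix $r_0\ge1$ so that the region $|z|^2\le10$ of $Z$ lies over the open $r_0$-neighbourhood of $D_0$. This is possible because the region is compact modulo $G_0$. Take $R>r_0$, and take $\Gamma$ as in Proposition 4.1.

The construction of §3 is $G_0$-equivariant. So each $\tau\in\mathcal T$ determines a closed set $C_\tau\subset Z$ and a resolution $\widetilde N_\tau$ of $Z/\langle\tau\rangle$.

By 4.1(2), the regions $|z|^2\le10$ belonging to different $\tau$ are disjoint, and the stabiliser $\Gamma_\tau$ of $D_\tau$ centralises $\tau$. By 4.1(3), the group $\Gamma$ acts freely away from the $C_\tau$, and $\Gamma_\tau/\langle\tau\rangle$ acts freely on $D_\tau$. It therefore acts freely on $\widetilde N_\tau$. There are finitely many conjugacy classes in $\mathcal T$, and each $D_\tau/\Gamma_\tau$ is compact, because $D/\Gamma$ is compact and the $D_\tau$ are uniformly separated.

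Put
$$X^\circ=\Big(Z\setminus\bigcup_\tau C_\tau\Big)\Big/\Gamma .$$
For one $\tau$ in each conjugacy class, use 3.2(1) to glue the region $|z|^2<10$ of $\widetilde N_\tau/\Gamma_\tau$ to $X^\circ$. The result is a closed symplectic manifold $X$. The complement of $X^\circ$ is a finite union of transverse connected submanifolds $E_{\tau,r}$ of codimension 2.

**Proposition 5.1.** *$X$ is simply connected and $c_1(X)=[\omega]$.*

*Proof.* Each $C_\tau$ is a fibrewise star-shaped neighbourhood of a submanifold of codimension 16. So the complement of these sets in $Z$ is simply connected, and $\pi_1(X^\circ)=\Gamma$. This group maps onto $\pi_1(X)$. By 3.2(3), every element of $\mathcal T$ lies in the kernel. By 4.1(1), it follows that $\pi_1(X)$ is trivial.

By Proposition 2.1, the class $c_1(X)-[\omega]$ vanishes on $X^\circ$. It is therefore a linear combination of the classes $[E_{\tau,r}]$. Evaluating on the spheres of 3.2(2) shows that every coefficient is zero. ∎

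## 6. Curves of bounded genus.

Fix $g$. We use the theorem that surfaces of bounded genus have Assouad–Nagata dimension at most two, uniformly.

**Theorem 6.1** ([BBE]; see [FuP] and [JL] for planar surfaces). *There is a constant $\kappa=\kappa(g)$ with the following property. For every closed Riemannian surface of genus at most $g$ and every $\ell>0$, there is a cover by sets of diameter at most $\kappa\ell$, such that each set of diameter at most $\ell$ meets at most three of them.*

With $c$ as in Proposition 2.2, put
$$\ell=24/c,\qquad \delta=(\kappa+1)\ell,\qquad r_1=r_0+2\delta+2 .$$
None of these constants depends on $\Gamma$. So we may carry out §5 with any
$$R>r_1+1+16/c^2.\tag{6.1}$$

Choose $o\in D$ at distance $3R$ from one of the $D_\tau$. By Proposition 4.1, the submanifolds $D_\tau$ and the points of $\Gamma o$ are at mutual distances at least $3R$, and $o$ has trivial stabiliser. Take the distance to their union, and truncate it to the interval $[r_0,R]$. This defines a continuous function
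$$\rho:X\to[r_0,R],$$
equal to $r_0$ near $X\setminus X^\circ$. Where $r_0<\rho<R$, it is the distance to a single totally geodesic submanifold of $D$, so it is smooth and convex.

For the rest of this section, $J$ is an almost complex structure on $X$ which equals $J_0$ where $\rho>r_0$. Also $u:\Sigma\to X$ is a closed connected $J$-holomorphic curve of genus at most $g$, and $f=\rho\circ u$. On $\{f>r_0\}$ we have the projection $\bar u$ to $D/\Gamma$ and its area form $dA$. For a Lipschitz function $\psi$ on $\Sigma$, we write $\mathcal E(\psi)=\int|d\psi|^2$. This depends only on the conformal structure.

**Proposition 6.2.** *If $\psi\ge0$ is a Lipschitz function on $\Sigma$ which vanishes where $f\le r_1$, then*
$$\int\psi^2\,dA\le\frac{16}{c^2}\,\mathcal E(\psi).$$

*Proof.* Choose a conformal metric $g_\Sigma$ on $\Sigma$. Choose also a smooth function $\eta\geq 0$, supported in $\{f>r_0\}$ and equal to 1 on $\{f\ge r_0+1\}$. We work with the conformal metric
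$$g_\varepsilon=\eta\,\bar u^*g_D+\varepsilon g_\Sigma$$
and its area form $dA_\varepsilon$.

Let $(B_\alpha)$ be a cover as in Theorem 6.1. It is locally finite, and hence finite. Consider the 1-Lipschitz functions
$$\max\{0,\ \ell/2-d(\cdot,B_\alpha)\}.$$
At each point at most three of them are non-zero, and their sum is at least $\ell/2$. Dividing by this sum, we obtain a partition of unity $(\phi_\alpha)$ with
$$\operatorname{diam}\operatorname{supp}\phi_\alpha\le\delta,\qquad \sum_\alpha|d\phi_\alpha|\le12/\ell=c/2 .$$

Suppose that the support of $\phi_\alpha$ contains a point $x$ with $f(x)\ge r_1$. A path of length at most $\delta$ from $x$ stays in $\{f>r_0+1\}$, because $\bar u$ and $f$ do not increase lengths there. So $\bar u$ maps the support into the ball of radius $\delta$ about $\bar u(x)$.

By 4.1(3), every non-trivial element of $\Gamma$ moves a lift of $\bar u(x)$ by at least $r_1>2\delta$. Hence this ball lifts to $D$. Using such a lift, put $\vartheta_\alpha=u^*\theta_\beta$. By Proposition 2.2,
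$$|\vartheta_\alpha|\le1,\qquad d\vartheta_\alpha\ge c\,dA .$$

Summing over these $\alpha$ and using Stokes' theorem, we obtain
$$c\int\psi^2dA\ \le\ -\sum_\alpha\int d(\psi^2\phi_\alpha)\wedge\vartheta_\alpha\ \le\ 2\,\mathcal E(\psi)^{1/2}\Big(\int\psi^2dA_\varepsilon\Big)^{1/2}+\frac c2\int\psi^2dA_\varepsilon .$$
The result follows on letting $\varepsilon\to0$. ∎

**Proposition 6.3.** *If $f\le r_1$ at some point of $\Sigma$, then $f\le r_1$ everywhere.*

*Proof.* For a regular value $r\in(r_0,R)$ of $f$, let
$$\Phi(r)=\int_{f=r}|df| .$$
By §2, $f$ is subharmonic on $\{r_0<f<R\}$, so $\Phi$ is non-decreasing. Since $\bar u$ is weakly conformal, the energy density of $f$ is at most $dA$.

Let $\psi=\min\{1,\max\{0,f-r_1\}\}$. By the coarea formula,
$$\mathcal E(\psi)=\int_{r_1}^{r_1+1}\Phi\ \le\ \frac1{R-r_1-1}\int_{r_1+1}^R\Phi\ \le\ \frac1{R-r_1-1}\int\psi^2dA .$$
Together with Proposition 6.2 and (6.1), this gives $\int\psi^2dA=0$.

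Thus $\bar u$, and hence $f$, is locally constant on $\{f>r_1\}$. Any component of this set is therefore both open and closed in $\Sigma$. By hypothesis it is not all of $\Sigma$, so the set is empty. ∎

## 7. Proof of Theorem 1.

Let $X$ be as in §6. The component $V$ of $\{\rho<R\}$ which contains the fibre over $o$ is a copy of $p^{-1}(B(o,R))\subset Z$.

On $B(o,R)$ let $\varphi=\frac12d(o,\cdot)^2$ and $\nu=\nabla\varphi$. Then $\mathrm{Hess}\,\varphi\ge1$ everywhere, and $\mathrm{Hess}\,\varphi\le C$ on $B(o,1)$ for some constant $C$. Let $\epsilon\ge0$ be a smooth function, supported in $B(o,1)$ and positive near $o$. On $V$ define
$$J(a,v)=(-Ia,\ Iv+\epsilon\,a\nu).$$
One checks at once that $J^2=-1$.

We take $\epsilon$ so small that $J$ is tame and $2C^2\epsilon\le1$. Since the tame structures on a symplectic vector space form a contractible space, $J$ extends to a tame structure on $X$ which equals $J_0$ where $\rho>r_0$.

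By (2.1) and (2.2), on $V$ we have
$$d\theta_\varphi(\xi,J\xi)\ \ge\ 2|v|^2+\epsilon|a\nu|^2-2C\epsilon|v||a\nu|\ \ge\ |v|^2+\tfrac12\epsilon|a\nu|^2 .\tag{7.1}$$

Recall that $\nu$ is a linear map from $W^\perp\cong\mathbb H^2$ to $W\cong\mathbb H^4$. Let
$$U=\{(W,I)\in V:\ \epsilon>0,\ \ \mathrm{im}\,\nu+I(\mathrm{im}\,\nu)=W\}.$$
This set is open. It is non-empty, because $\nu$ takes every direction near $o$, and the second condition holds when $I=i$ and $\nu$ has columns $(1,j,0,0)$ and $(0,0,1,j)$.

At a point of $U$, the equation $a\nu=0$ implies $aI\nu=-Ia\nu=0$, and so $a=0$. Hence (7.1) is strictly positive on $U$ for $\xi\ne0$.

Now let $u:\Sigma\to X$ be a closed connected $J$-holomorphic curve of genus at most $g$ which meets $U$. Since $\rho=r_0$ on $U$, Proposition 6.3 shows that $u(\Sigma)\subset V$. The form $u^*d\theta_\varphi$ is then exact, and it is non-negative by (7.1), so it vanishes. Therefore $du=0$ on the non-empty open set $u^{-1}(U)$, and by connectedness $u$ is constant.

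A non-constant stable map of genus zero through a point of $U$ would have a non-constant component through that point. There is no such component, so $X$ is not uniruled. With Proposition 5.1, this proves Theorem 1. ∎

**Corollary 7.1.** *$X$ admits no non-trivial Hamiltonian circle action. It is not symplectically deformation equivalent to any uniruled projective manifold, and in particular not to a complex Fano manifold.*

*Proof.* In each case $X$ would be uniruled, by [Mc2] or by [Ko] and [Ru]. ∎

## 8. Proof of Theorem 2.

We keep $g$ fixed and let $R\to\infty$. Since $X$ contains $V$,
$$c_1^{26}[X]=\int_X\omega^{26}\ \ge\ \int_{p^{-1}(B(o,R))}\omega^{26}\ \longrightarrow\ \infty .$$

For the Euler characteristic, let $M$ be the orbifold $D/\Gamma$ and let $M_0$ be its singular locus. Then $M_0$ is a closed manifold modelled on $D_0$, with isotropy of order three. So
$$\chi(M\setminus M_0)=\chi_{\rm orb}(M)-\tfrac13\chi(M_0).$$

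The set $X^\circ$ is homeomorphic to an $F$-bundle over $M\setminus M_0$, and $\chi(F)=16$. Its complement fibres over an $F$-bundle over $M_0$, with fibre $\{q_1q_2=0\}\subset Q$. This fibre is compact and contains all $16+4+4$ fixed points of the toric manifold $Q$, so its Euler characteristic is 24. Hence
$$\chi(X)=16\Big(\chi_{\rm orb}(M)+\tfrac{71}3\,\chi(M_0)\Big).$$

The dimensions of $D$ and $D_0$ are divisible by four, and their compact duals have Euler characteristics 15 and 5. By Hirzebruch proportionality, $\chi_{\rm orb}(M)$ and $\chi(M_0)$ are therefore fixed positive multiples of the volumes of $M$ and $M_0$. As $M$ contains an embedded ball of radius $R$, we conclude that $\chi(X)\to\infty$. ∎

**Corollary 8.1.** *In dimension 52 there are infinitely many homotopy types, and infinitely many complex cobordism classes, of simply connected symplectic Fano manifolds which are not uniruled.*

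*Remark 8.2.* We do not claim that 52 is the least possible dimension. It arises because §7 needs $\dim W\le2\dim W^\perp$, the Fano condition needs the reverse inequality, and §4 needs real rank at least two.
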